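\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Sc}{\mathcal S}
\newcommand{\N}{\mathcal N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ZZ}{\mathbf Z}

\title{Endoscopic transfer and congruences modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 22E35}
\keywords{Endoscopic transfer, Jacquet--Langlands correspondence, orbital integrals, congruences mod $\ell$}

\begin{document}

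\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, and let $\ell\ne p$ be a good prime for its root system. We prove that the Langlands--Shelstad transfer of a $\overline\ZZ_\ell$-valued test function can be chosen $\overline\ZZ_\ell$-valued. There is no condition on $p$ or on ramification, and $\ell$ need not be banal. Consequently, endoscopic transfer preserves congruences of any order between stable distributions. We also show that the statement fails at every bad prime.

For inner forms of $\GL_n$, a test function is integral in the cocentre if and only if its Jacquet--Langlands transfer is, for every $\ell\neq p$. The proof also gives an integral form of Harish-Chandra's density theorem for classical Lie algebras, in every residue characteristic.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{}
Let $F$ be a finite extension of $\mathbf Q_p$ with residue field $\mathbf F_q$, and let $\ell\neq p$ be a prime. Several cases of local functoriality are known to respect reduction modulo $\ell$. Vignéras \cite{Vi1} proved this for the Langlands correspondence of $\GL_n(F)$, and Dat \cite{Da} for the Jacquet--Langlands transfer to a division algebra. Sécherre \cite{Se} counted congruent cuspidal representations of $\GL_m(D)$ with a view to arbitrary inner forms, and that case was settled by Mínguez and Sécherre \cite{MS1}. They later studied the transfer of cuspidal representations of classical groups \cite{MS2}.

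These results concern particular groups and semisimplified reductions. The Jacquet--Langlands correspondence, however, is dual to a transfer of test functions, and such a transfer exists for every reductive group and every endoscopic datum. We determine the primes at which this transfer is integral.

\subsection{}\label{setting}
Identify $\mathbf C$ with $\overline{\mathbf Q}_\ell$ and put $R=\overline\ZZ_\ell$. Let $G$ be a connected reductive $F$-group. Let $H$ be an endoscopic group of $G$, not necessarily elliptic, with an embedding ${}^LH\to{}^LG$ (see Remark \ref{zext} if there is none). Let $\Delta$ be the transfer factor of \cite{LS1}, without the term $\Delta_{IV}$.

We make two normalizations. First, the nonzero values of $\Delta$ are units of $R$. Up to a global constant they are roots of unity as soon as the embedding comes from a finite Galois extension. Second, all Haar measures give open pro-$p$ subgroups a volume in $R^\times$.

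Write $J$ and $SJ$ for the ordinary and stable orbital integrals, normalized by the square root of the Weyl discriminant. A \emph{transfer} of $f\in C_c^\infty(G(F))$ is a function $f^H\in C_c^\infty(H(F))$ such that
\begin{equation}\label{match}
SJ(\gamma_H,f^H)=\sum_\gamma\Delta(\gamma_H,\gamma)J(\gamma,f)
\end{equation}
for all strongly $G$-regular $\gamma_H$. Transfers exist by the work of Waldspurger and Ngô \cite{W1,W2,Ngo}.

Recall that the \emph{bad} primes of an irreducible root system are: none in type $A$; $2$ in types $B,C,D$; $2$ and $3$ in types $G_2,F_4,E_6,E_7$; and $2$, $3$ and $5$ in type $E_8$. A prime is \emph{good} for $G$ if it is bad for no component of the absolute root system.

\begin{theo}\label{main}
Suppose that $\ell$ is good for $G$. Then every $R$-valued function in $C_c^\infty(G(F))$ has an $R$-valued transfer to $H(F)$.
\end{theo}

The existence proof for transfer does not control denominators, and familiar transfers, such as Euler--Poincaré functions, do have denominators $q^i-1$. By the theorem, these can be removed at all good primes.

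Say that two distributions are congruent modulo an ideal $\mathfrak a\subset R$ if their difference takes values in $\mathfrak a$ on $R$-valued test functions. Duality gives the following.

\begin{coro}
Suppose that $\ell$ is good for $G$. If two stable distributions on $H(F)$, for instance two stable virtual characters, are congruent modulo $\mathfrak a$, then so are their transfers to $G(F)$.
\end{coro}

\subsection{}
The hypothesis on $\ell$ cannot be weakened for any root system.

\begin{theo}\label{sharp}
Let $G$ be split, almost simple and simply connected, and let $\ell\ne p$ be bad for $G$. If $F$ contains sufficiently many roots of unity, then some $R$-valued function in $C_c^\infty(G(F))$ has no $R$-valued transfer to some split elliptic endoscopic group.
\end{theo}

\subsection{}
In type $A$ all primes are good. For the groups studied in \cite{Se} there is also a converse.

\begin{theo}\label{JL}
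Let $G=\GL_m(D)$ be an inner form of $H=\GL_n(F)$, and let $\ell\ne p$ be arbitrary. A function $f\in C_c^\infty(G)$ has the same orbital integrals as some $R$-valued function if and only if $f^H$ does.
\end{theo}

This controls congruences of every order between traces. It is complementary to \cite{MS1}, which controls multiplicities in the reduction.

\subsection{}
These results come from statements on Lie algebras.

\begin{theo}\label{lie}
Suppose that $\ell$ is good for $G$. Then every $R$-valued test function on $\mathrm{Lie}(G)(F)$ has an $R$-valued transfer to $\mathrm{Lie}(H)(F)$.
\end{theo}

\begin{theo}\label{density}
Let $G$ be $\GL_m(D)$ or the unitary group of a hermitian space. If $\ell$ is odd, $G$ may also be a symplectic group or the special orthogonal group of a quadratic space. A test function on $\mathrm{Lie}(G)(F)$ whose semisimple orbital integrals all lie in $R$ has the same orbital integrals as some $R$-valued function.
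\end{theo}

The closest earlier work is that of Vignéras \cite{Vi2}, who constructed orbital integrals over rings in which $p$ is invertible and proved the density of the family of \emph{all} orbital integrals, and that of Vignéras and Waldspurger \cite{VW}, who studied the primes modulo which Harish-Chandra's theory of regular orbital integrals remains valid. The spectral form of the density theorem is more fragile: for split groups it holds only at banal primes, by a theorem of He \cite{He}.

\subsection{}
Here is the plan of the proof of Theorem \ref{lie}. By descent and induction, the obstruction to the integrality of $f^H$ is concentrated on the nilpotent cone. Over $\mathbf C$, such an obstruction is removed by comparing its degree of homogeneity with that of its Fourier transform \cite{HC,W1}. This is not available modulo $\ell$, where $q$ is a root of unity.

We show instead that the obstruction vanishes as soon as $H$ has \emph{one} suitable classical factor. Dual pairs reduce this to two nilpotent orbits. The zero orbit is treated on the Bruhat--Tits building. The minimal orbit of a symplectic algebra is reduced to the zero orbit of an orthogonal algebra. Since every proper semisimple endoscopic group has a classical factor, only types $A$, $E_6$ and $E_7$ remain, with $H$ the quasi-split inner form. There an uncertainty principle on $G$ applies.

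We do not treat twisted endoscopy or local fields of characteristic $p$. We do not know whether Theorem \ref{lie}, as opposed to Theorem \ref{main}, holds at bad primes.

\section*{Notation and conventions}

A \emph{unit} is an element of $R^\times$. Roots of unity and powers of $\sqrt p$ are units. We write $\Sc(X)$ for the space of locally constant compactly supported functions on $X$, and $\Sc(X,R)$ for the $R$-valued ones. A distribution is \emph{integral} if it maps $\Sc(X,R)$ into $R$.

A measure on an $F$-analytic manifold is \emph{admissible} if, in local coordinates, it is locally a unit times the standard measure. This applies to the Haar measures of \S\ref{setting} and to their quotients. All measures below are admissible. By the implicit function theorem, integration along the fibres of a surjective submersion $X\to X'$ maps $\Sc(X,R)$ onto $\Sc(X',R)$.

Gothic letters denote $F$-points of Lie algebras. Fourier transforms are taken with respect to a nondegenerate invariant form, a character $\psi$ of $F$ and the self-dual measure. They preserve $R$-valued functions.

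\section{Reminders on orbital integrals}

\subsection{}
Let $I(\g)$ be the space of $G(F)$-coinvariants of $\Sc(\g)$. By \cite[Theorem 3.1]{HC}, it is the quotient of $\Sc(\g)$ by the common kernel of the regular semisimple orbital integrals. Let $SI(\g)$ be the quotient by the common kernel of the stable ones. An element of either space is \emph{integral} if it comes from $\Sc(\g,R)$.

\begin{lemm}\label{free}
The integral elements of $I(\g)$, or of $SI(\g)$, are the $R$-span of a $\mathbf C$-basis.
\end{lemm}

\begin{proof}
Rescale the regular orbital integrals, ordinary or stable, to be $\ZZ_\ell$-valued on $\Sc(\g,\ZZ_\ell)$. The image of $\Sc(\g,\ZZ_\ell)$ is then a countably generated submodule of a product of copies of $\ZZ_\ell$. Its submodules of finite rank embed in finite products, so it is free by Pontryagin's criterion. A basis remains linearly independent over $\overline{\mathbf Q}_\ell$.
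\end{proof}

Thus integrality in $SI(\g)$ can be tested against integral stable distributions.

\subsection{}
Let $\chi:\g\to\cc$ be the adjoint quotient, and let $\N=\chi^{-1}(0)$. For $\omega\subset\cc$ open and compact, $1_\omega$ denotes the characteristic function of $\chi^{-1}(\omega)$. An element $f$ of $I(\g)$ or $SI(\g)$ is \emph{integral at} $c\in\cc$ if $1_\omega f$ is integral for some neighbourhood $\omega$ of $c$. By compactness, $f$ is integral if and only if it is integral at every point.

We call $f$ \emph{almost integral} if it is integral at every point outside the image of the centre $\mathfrak z$ of $\g$. We consider three properties of $G$, the first two for nonabelian $G$ only.
\begin{itemize}
\item[(P)] Every almost integral element of $I(\g)$ is integral.
\item[(SP)] Every almost integral element of $SI(\g)$ is integral.
\item[(D)] If $f\in I(\g)$ and $J(s,f)\in R$ for all semisimple $s\in\g$, then $f$ is integral.
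\end{itemize}
After a central translation, it suffices in each case to prove integrality at $0$.

The next lemma is essentially in \cite{Vi2}. It also applies to full orthogonal groups.

\begin{lemm}\label{rao}
Let $X$ be an invariant locally closed subset of a fibre $\chi^{-1}(c)$. The module of coinvariants of $\Sc(X,R)$ is free, of rank the number of orbits in $X$. Every integral invariant distribution on an invariant open subset of $X$ extends to one on $X$.

An element $f\in I(\g)$ is integral at $c$ if and only if $D(f)\in R$ for all integral invariant distributions $D$ on $\chi^{-1}(c)$.
\end{lemm}

\begin{proof}
There are finitely many orbits. For a single orbit the coinvariants are isomorphic to $R$, by integration. By right exactness, the coinvariants for $X$ have one generator for each orbit, and these may be chosen to include generators for a given invariant open subset. All orbital integrals converge \cite{Rao}, and they are linearly independent. So the generators are linearly independent over $\mathbf C$, which gives the first two assertions.

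If $f$ satisfies the last condition, then, modulo $\Sc(\g,R)$, it is equivalent to a function vanishing on $\chi^{-1}(c)$. Such a function vanishes over a neighbourhood of $c$. The converse is clear.
\end{proof}

\begin{lemm}\label{centre}
Let $f$ be in $I(\g)$ or $SI(\g)$.
\begin{enumerate}
\item If $f$ is integral at $c+z$ for arbitrarily small $z\in\mathfrak z$, then it is integral at $c$. In particular, if $\mathfrak z\neq0$ and $f$ is integral at all nonzero points, then it is integral.
\item Let $G=G_1\times G_2$ be semisimple. If $G_1$ has \textup{(SP)}, then so does $G$.
\item Property \textup{(D)} is stable under products.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), note that $f$ is invariant under small central translations. For (2), expand $f$ in a basis of $SI(\g_2)$ given by Lemma \ref{free}; the coefficients are almost integral elements of $SI(\g_1)$. For (3), expand $f$ in such a basis of $I(\g_2)$. Property (D) for $G_2$ shows that the coefficients have semisimple orbital integrals in $R$, and (D) for $G_1$ applies to them.
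\end{proof}

\subsection{}\label{descent}
Let $L=G_s$ be the centralizer of a semisimple $s\in\g$. Let $\mathfrak l'$ be the set of $X\in\mathfrak l$ such that $\mathrm{ad}\,X$ is invertible on $\g/\mathfrak l$. Integration along the submersion $G(F)\times\mathfrak l'\to\g$ attaches to $h\in\Sc(\mathfrak l')$ an element $j(h)\in I(\g)$ such that
\begin{equation}\label{push}
J(X,j(h))=\sum_{X'}J^L(X',h),
\end{equation}
where $X'$ runs over the $L(F)$-classes in $\mathfrak l'$ that are $G(F)$-conjugate to $X$. If $h$ is $R$-valued, then $j(h)$ is integral.

Harish-Chandra's descent says that, over a small neighbourhood of $c$, any $f\in I(\g)$ is a sum $\sum_s j(f_s)$. Here $s$ runs over the semisimple classes in $\chi^{-1}(c)$, and $J(X,f)=J^{G_s}(X,f_s)$ for semisimple $X\in\g_s$ near $s$. Fibre integration is surjective on $R$-valued functions. Hence $f$ is integral at $c$ if and only if each $f_s$ is integral at the image of $s$. The same holds on the group, with connected centralizers, if we allow the $f_s$ to be chosen. We deduce:

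\begin{lemm}\label{Dalmost}
Suppose that $G_s$ has \textup{(D)} and $J(s,f)\in R$ for every noncentral semisimple $s$. Then $f$ is almost integral.
\end{lemm}

For a parabolic subgroup $P=MN$, the constant term $f_M\in I(\mathfrak m)$ is characterized by $J^M(X,f_M)=J(X,f)$ for $G$-regular $X$. If an open pro-$p$ subgroup $K$ fixes $f$, then $f_M$ is a combination, with unit coefficients, of the functions
\[
X\mapsto\int_{\mathfrak n}f(g(X+U))\,dU,\qquad g\in K\backslash G(F)/P(F).
\]
So the constant term preserves integrality. It passes to $SI$ and commutes with the Fourier transform. We call $f$ \emph{cuspidal} if $f_M=0$ for all $M\ne G$.

\subsection{}\label{known}
On Lie algebras, we normalize the transfer factors so that their nonzero values are roots of unity. They satisfy $\Delta(t^2Y,t^2X)=\Delta(Y,X)$. We use the following results, valid for all $p$.
\begin{itemize}
\item[(W)] Transfer defines a map $I(\g)\to SI(\h)$. The Fourier transform passes to $SI(\h)$ and, for compatible forms, commutes with transfer up to a root of unity. See \cite{W1,W2,Ngo} and \cite[4.10]{W3}.
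\item[(LS)] Let $s_H$ and $s$ be corresponding semisimple elements, in the groups or in the Lie algebras, with $H_{s_H}$ quasi-split. Then the connected centralizer $H_{s_H}$ is endoscopic for $G_s$. Near $(s_H,s)$, the factor $\Delta$ is a constant multiple of the Lie algebra transfer factor of this pair \cite[Theorem 1.6.A]{LS2}. With our normalizations the constant is a unit.
\item[(A)] If $G$ is quasi-split, a cuspidal element of $SI(\g)$ lifts to a cuspidal element of $I(\g)$ whose regular orbital integrals are constant on stable classes. See \cite[Lemma 3.4]{Ar} and \cite[4.10]{W3}.
\item[(K)] Give inner forms compatible measures, and let $e$ be the Kottwitz sign. For semisimple $s$, the sum $\sum e(G_{s'})J(s',\cdot)$ over the classes $s'$ in the stable class of $s$ is a stable distribution. On a common elliptic torus, the Shalika germs of the zero orbit for $G_s$ and $G_{s'}$ differ by the factor $e(G_s)e(G_{s'})$. See \cite[\S\S1, 3]{Ko1}.
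\end{itemize}
Compatible measures come from one algebraic volume form, so they are simultaneously admissible.

\begin{lemm}\label{away}
Let $G$ be semisimple. Suppose that the conclusion of Theorem \ref{lie} holds for $G_s$, for all semisimple $s\neq0$. If $f\in I(\g)$ is almost integral, then $f^H$ is integral at every nonzero point.
\end{lemm}

\begin{proof}
A nonzero point is the image of a semisimple $s_H\ne0$ with quasi-split centralizer: take the semisimple part of a point of the Kostant section. By \S\ref{descent} and (LS), the stable orbital integrals of $f^H$ near $s_H$ are those of a combination, with unit coefficients, of the transfers of the $f_s$ to $\h_{s_H}$. The $f_s$ may be taken integral, so this combination is represented by an $R$-valued function $h$. By \eqref{push}, $j(h)$ agrees with $f^H$ in $SI(\h)$ near the given point.
\end{proof}

\section{Two integrality criteria}

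\subsection{}
Call $e\in\N$ \emph{distinguished} if its centralizer $\g^e$ consists of nilpotent elements. This condition can be checked over $\overline F$. The next proof is an elementary form of the wave front argument used for complex distributions in \cite{Ai}.

\begin{prop}\label{uncertainty}
Let $\g$ be semisimple, with no distinguished nilpotent element. Let $D:\Sc(\g,R)\to\mathbf C/R$ be $R$-linear and invariant. If $D$ and its Fourier transform are both supported on $\N$, then $D=0$.
\end{prop}

\begin{proof}
Suppose not. Choose an orbit $O$ which is open in the support of $D$, and a point $e\in O$. Near $e$ we have $D=a\mu_O$, where $a\in\mathbf C/R$ is nonzero and $\mu_O$ is an admissible invariant measure.

Choose a non-nilpotent $Y\in\g^e$, a lattice $\Lambda\subset\g$ with dual $\Lambda^*$, and a uniformizer $\varpi$. Fix $b$ such that $Y+\varpi^b\Lambda^*$ does not meet $\N$. Put
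\[
f_n(X)=\psi\big(\varpi^{-n-b}\langle Y,X-e\rangle\big)\,1_{e+\varpi^n\Lambda}(X).
\]
The Fourier transform of $f_n$ is supported on $\pm\varpi^{-n-b}(Y+\varpi^b\Lambda^*)$. Hence $D(f_n)=0$.

On the other hand, $Y$ is orthogonal to the tangent space $[\g,e]$. So $\langle Y,X-e\rangle$ is bounded by a constant times $|\varpi|^{2n}$ on $O\cap(e+\varpi^n\Lambda)$. For large $n$, this set is a coordinate ball of $O$ on which $f_n=1$. Its volume is a unit, so $D(f_n)\ne0$, a contradiction.
\end{proof}

\subsection{}
Now let $G=G(V)$ be the full isometry group of a quadratic, symplectic or hermitian space $V$, or the linear group of a vector space $V$ over a division algebra. For odd $\ell$, the coinvariants of $\mathrm O(V)$ are identified with the $\mathrm O(V)$-fixed part of those of $\SO(V)$, compatibly with integrality.

If $V$ is symplectic of dimension $2n$, write $X_v$ for the endomorphism $u\mapsto(u,v)v$, and put
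\begin{equation}\label{mua}
\mu_a(f)=|a|^n\int_Vf(aX_v)\,dv,\qquad a\in F^\times/F^{\times2}.
\end{equation}
These are integral distributions. For odd $\ell$, they induce admissible measures on the nilpotent orbits of rank one.

The proof below is an integral version of the removal of a column by Kraft and Procesi \cite{KP}. The computation of coinvariants is as in Rallis \cite{Ral}.

\begin{prop}\label{strata}
Let $f\in I(\g)$ be almost integral, with $f(0)\in R$. Then $f$ is integral at $0$ in each of the following cases.
\begin{enumerate}
\item $G$ is linear or unitary.
\item $\ell$ is odd; $G$ is $\Sp(V)$, or $\mathrm O(V)$ with $\dim V\geqslant3$; all nonabelian $\Sp(V')$ and $\SO(V')$ with $\dim V'<\dim V$ have \textup{(P)}; and, if $G=\Sp(V)$, all $\mu_a(f)$ lie in $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\g_m$ and $\N_m$ be the sets of elements of rank $m$ in $\g$ and in $\N$. We first describe $\g_m$.

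Let $V'$ be a space of dimension $m$. It is symplectic if $V$ is quadratic, quadratic if $V$ is symplectic, and skew-hermitian if $V$ is hermitian. Put $G'=G(V')$. Let $E$ be the set of injective maps $w:V'\to V$, with the two moment maps
\[
\nu(w)=ww^*\in\g,\qquad \nu'(w)=w^*w\in\g'.
\]
In the linear case, $E$ is the set of pairs $(w,w^*)$ with $w:V'\to V$ injective and $w^*:V\to V'$ surjective.

The map $\nu$ is a principal $G'(F)$-bundle over an open and closed subset $\g_{V'}$ of $\g_m$. These subsets partition $\g_m$ as $V'$ runs over isometry classes: one recovers $V'$ from $X$ as $V/\ker X$ with the form $(Xu,v)$. The map $\nu'$ is a submersion onto an open set $U\subset\g'$. By Witt's theorem, its fibres are $G(F)$-orbits. The Haar measure on $E$ is invariant under both groups. Fibre integration therefore gives isomorphisms
\begin{equation}\label{theta}
\Sc(\g_{V'},R)_{G(F)}\simeq\Sc(E,R)_{G(F)\times G'(F)}\simeq\Sc(U,R)_{G'(F)},
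\end{equation}
as one checks on stalks, and likewise over $\mathbf C$. The characteristic polynomials of $\nu(w)$ and $\nu'(w)$ differ by a power of the variable.

We prove by induction on $m$ that, modulo integral elements, $f$ is represented by a function vanishing on $\N_0\cup\dots\cup\N_m$. For $m=\dim V-1$ this is the proposition. For $m=0$, and for $m=1$ in the symplectic case, it follows from the hypotheses.

For any other $m<\dim V$, suppose that the function $f$ vanishes on the nilpotent elements of rank $<m$. Multiplying by some $1_\omega$, we may suppose that it vanishes on all elements of rank $<m$. Its restriction to $\g_{V'}$ then has compact support. By \eqref{theta} and extension by zero, it defines an element $f'\in I(\g')$.

We claim that $f'$ is integral at every $c'\ne0$. Let $D'$ be an integral invariant distribution on the fibre over $c'$. By \eqref{theta} it gives an integral invariant distribution on $\g_{V'}\cap\chi^{-1}(c)$ for some $c$. The point $c$ has both zero and nonzero eigenvalues, so it is not central. Extend this distribution by zero to $\g_m\cap\chi^{-1}(c)$. By Lemma \ref{rao}, extend it further to an integral invariant distribution $D$ on the elements of rank $\leqslant m$ in $\chi^{-1}(c)$. Since $f$ vanishes in rank $<m$, we have $D'(f')=D(f)\in R$. The claim follows from Lemma \ref{rao}.

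Thus $f'$ is integral. This follows from Lemma \ref{centre}(1) if $\g'$ has nonzero centre, and from (P) otherwise.

Finally, an integral invariant distribution on $\N\cap\g_{V'}$ corresponds by \eqref{theta} to one on the nilpotent elements of $U$. This extends to the nilpotent cone of $\g'$ by Lemma \ref{rao}, so its value on $f$ lies in $R$. By Lemma \ref{rao} again, $f|_{\N_m}$ is the sum of an $R$-valued function and of functions $\phi-{}^g\phi$ with $\phi\in\Sc(\N_m)$. Extend all of these to $\g$ so that they vanish on nilpotent elements of smaller rank, and subtract them from $f$. This completes the induction.
\end{proof}

\begin{coro}\label{typeA}
Linear and unitary groups have \textup{(D)}, for every $\ell\ne p$.
\end{coro}

\begin{proof}
The centralizer of a noncentral semisimple element is a product of such groups of smaller absolute rank, over finite extensions of $F$. Apply induction, Lemmas \ref{centre}(3) and \ref{Dalmost}, and Proposition \ref{strata}.
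\end{proof}

\section{The value at the origin}\label{origin}

Throughout this section we assume:
\begin{itemize}
\item[(H)] $\ell$ is odd, and $G$ is nonabelian. It is $\Sp(V)$ or $\SO(V)$, or else $\GL_n$ or a unitary group in $n$ variables with $\ell\nmid n$.
\end{itemize}

\subsection{}\label{Yset}
Fix a minimal Levi subgroup $M_0$, and let $W$ be the relative Weyl group. If $G=\GL_n$, let $\mathcal Y$ be the set of vectors of sum zero in $\mathbf F_\ell^n$. Otherwise $W$ is a group of signed permutations of type $B_r$ or $D_r$, and we put $\mathcal Y=\mathbf F_\ell^r$. These $W$-sets are studied in \cite{So}. By inspection:
\begin{itemize}
\item[$(*)$] The stabilizer of each point of $\mathcal Y$ is a parabolic subgroup. A parabolic subgroup of corank $d$ has exactly $\ell^d$ fixed points.
\end{itemize}
Property $(*)$ also holds for a reflection subgroup of $W$ of full rank. Indeed, such a subgroup is $S_n$ in the first case. In the second case it is a product of groups of types $B$ and $D$, acting on blocks of coordinates.

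If $W$ has positive rank, any $\ell$-subgroup of $W$ fixes a nonzero point of $\mathcal Y$. It therefore lies in a proper parabolic subgroup, and fixes a nonzero vector of the reflection representation. All of this remains true after an unramified extension of $F$.

\begin{prop}\label{cusp}
Let $f$ be an almost integral element of $I(\g)$ or $SI(\g)$. There are an integral element $f_1$ and a neighbourhood $\omega$ of $0$ such that $1_\omega(f-f_1)$ is cuspidal.
\end{prop}

\begin{proof}
For a Levi subgroup $M$, let $A_M$ be the maximal split torus in its centre, with Lie algebra $\mathfrak a_M$. Put $d(M)=\dim A_M/A_G$. Suppose that $f_M=0$ whenever $d(M)>d$, for some $d\geqslant1$. It suffices to modify $f$ so that $d$ can be replaced by $d-1$.

Let $L\supset M_0$ be a proper Levi subgroup. By Lemma \ref{centre}(1), applied to small generic elements of $\mathfrak a_L$, the constant term $f_L$ is integral. Represent its Fourier transform by $h\in\Sc(\mathfrak l,R)$. Choose $Z\in\mathfrak a_L$ with centralizer $L$, so large that $h(\cdot-Z)$ is supported in $\mathfrak l'$. Let $\phi^L$ be the integral element whose Fourier transform is $j(h(\cdot-Z))$.

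Let $X$ be regular, and elliptic in $\mathfrak m$, where $M\supset M_0$. The classes $X'$ in \eqref{push} correspond to the $G(F)$-conjugates of $Z$ that commute with $X$. These conjugates are the elements of $WZ\cap\mathfrak a_M$. Hence
\[
J(X,\widehat{\phi^L})=\sum_{Z'\in WZ\cap\mathfrak a_M}J^M(X-Z',\widehat{f_M}).
\]
In the stable case, summing \eqref{push} over a stable class gives the same formula with $SJ$.

It follows that $(\phi^L)_M=0$ if $d(M)>d$. If $d(M)=d$, the Fourier transform of $(\phi^L)_M$ is $\sum_{Z'}\widehat{f_M}(\cdot-Z')$: both are cuspidal, and they have the same elliptic orbital integrals. Translation corresponds to multiplication by an additive character, which is trivial over a neighbourhood of $0\in\cc$. Over such a neighbourhood we get
\[
(\phi^L)_M=\big|(W/W^L)^{W^M}\big|\,f_M,
\]
where $W^L$ and $W^M$ are the relative Weyl groups of $L$ and $M$.

By $(*)$, the set $\mathcal Y-\{0\}$ is a disjoint union of sets $W/W^{L_i}$ with $L_i\ne G$. The integral element $\phi=\sum_i\phi^{L_i}$ satisfies $\phi_M=(\ell^d-1)f_M$ near $0$ whenever $d(M)=d$. Since $\ell^d-1$ is a unit, we may replace $f$ by $1_\omega(f-(\ell^d-1)^{-1}\phi)$.
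\end{proof}

\subsection{}
Let $\mathsf G$ be a connected reductive group over $\mathbf F_q$, with Lie algebra $\mathsf g$, abstract Cartan subgroup $\mathsf T$ and absolute Weyl group $\mathsf W$. An element of $\mathsf g$ or $\mathsf g^*$ is \emph{nilpotent} if the closure of its geometric orbit contains $0$. In $\mathsf g$, this means that it lies in the Lie algebra of the unipotent radical of a Borel subgroup. In $\mathsf g^*$, it means that it vanishes on a Borel subalgebra. In this paragraph $\psi$ is a nontrivial character of $\mathbf F_q$.

We use the Lie algebra version of Deligne--Lusztig induction, due to Springer and Lusztig (see \cite{Le}). We give the argument because we need it for all $p$ and $q$, with control of denominators.

\begin{lemm}\label{springer}
Suppose that every $\ell$-subgroup of $\mathsf W$ fixes a nonzero element of $X^*(\mathsf T)$. There is an invariant function $h:\mathsf g(\mathbf F_q)\to R$ which equals $1$ on nilpotent elements, and whose Fourier transform vanishes on nilpotent elements.
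\end{lemm}

\begin{proof}
Consider the Grothendieck--Springer map $\pi:\widetilde{\mathsf g}=\mathsf G\times^{\mathsf B}\mathsf b\to\mathsf g\times\mathsf t$, and put $\mathcal K=\pi_*\overline{\mathbf Q}_\ell$. We claim that $\mathcal K$ is $\mathsf W$-equivariant, compatibly with the Frobenius $\Phi$, and that the $\mathsf W$-invariant part of its direct image on $\mathsf g$ is the constant sheaf.

Suppose first that the centre of $\mathsf G$ is a torus. Then all roots have nonzero differential. The variety $\widetilde{\mathsf g}\times_{\mathsf g}\widetilde{\mathsf g}$ is a union of vector bundles of dimension $\dim\mathsf g$, with fibres $\mathsf b\cap{}^w\mathsf b$. In each of them the conjugates of regular elements of $\mathsf t$ are dense. So $\widetilde{\mathsf g}\to\mathsf g$ is small, and is a $\mathsf W$-torsor over this regular locus. The claim follows by intermediate extension. In general, embed $\mathsf G$ in $(\mathsf G\times\mathsf T)/Z(\mathsf G)$, whose centre is a torus, and restrict.

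For $X\in\mathsf g(\mathbf F_q)$ and $v\in\mathsf W\Phi$, let $Q_v(X)$ be the alternating trace of $v$ on the cohomology of the fibre of $\widetilde{\mathsf g}$ over $X$. The claim gives
\begin{equation}\label{avg}
|\mathsf W|^{-1}\sum_{v\in\mathsf W\Phi}Q_v(X)=1.
\end{equation}
For $Z\in(\mathsf t^*)^v$, put
\[
h_{v,Z}(X)=\sum_{t\in\mathsf t^v}\mathrm{tr}(v,\mathcal K_{X,t})\,\psi(\langle Z,t\rangle).
\]
If $X$ is nilpotent, only $t=0$ contributes, so $h_{v,Z}(X)=Q_v(X)$.

The Fourier transform of $h_{v,Z}$ at $Y$ is a trace on the compactly supported cohomology of $\widetilde{\mathsf g}$, with coefficients in the Artin--Schreier sheaf of $\langle Y,X\rangle+\langle Z,t\rangle$. This cohomology vanishes unless that linear form is zero on some fibre $\mathsf b$. If $Y$ is nilpotent, it vanishes on a Borel subalgebra $\mathsf b'$, and $\mathsf b\cap\mathsf b'$ maps onto $\mathsf t$. Thus, if $Z\ne0$, the Fourier transform of $h_{v,Z}$ vanishes on nilpotent elements.

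It remains to remove the denominator in \eqref{avg}. Apply Brauer's theorem \cite[\S10.2]{Ser} to the quotient of $\mathsf W\rtimes\langle\Phi\rangle$ by a central power of $\Phi$. It gives
\[
1=\sum_ia_i\,\mathrm{Ind}_{E_i}\theta_i,
\]
where $a_i\in\ZZ_{(\ell)}$, each $E_i$ is the product of an $\ell$-group and a cyclic group of order prime to $\ell$, and $\theta_i$ is a character of $E_i$. Then \eqref{avg} becomes
\begin{equation}\label{brauer}
1=\sum_i\frac{a_i}{|E_i\cap\mathsf W|}\sum_{v\in E_i\cap\mathsf W\Phi}\theta_i(v)Q_v(X).
\end{equation}

Let $P$ be the Sylow $\ell$-subgroup of $E_i\cap\mathsf W$. It is normal in $E_i$. The space $(\mathsf t^*)^P$ is nonzero, since it contains the differential of a primitive $P$-invariant character. Each coset $Pv\subset E_i\cap\mathsf W\Phi$ acts on this space as a Frobenius map, and so fixes some $Z\ne0$. On that coset, replace $Q_{uv}$ by $h_{uv,Z}$ in the right-hand side of \eqref{brauer}. The resulting function $h$ has the two required properties on nilpotent elements.

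Finally, $|P|^{-1}\sum_{u\in P}\theta_i(uv)h_{uv,Z}(X)$ is the trace of $v$ on the $P$-invariants of
\[
\theta_i\otimes H^*(\mathsf t,\mathcal K_X\otimes\mathcal L_Z),
\]
where $\mathcal L_Z$ is the Artin--Schreier sheaf of $Z$. A power of each eigenvalue is a Frobenius eigenvalue of a projective variety. So this trace is an algebraic integer, and $h$ is $R$-valued.
\end{proof}

\subsection{}\label{finite}
Let $\mathcal B$ be the building of the simply connected cover $G_{sc}$ of the derived group. For a facet $\tau$, let $\g_\tau\subset\g_{sc}$ be the Lie algebra of the parahoric group scheme, and let $\mathsf G_\tau$ be the reductive quotient of its special fibre. For a function $h$ on $\mathsf g_\tau(\mathbf F_q)$, let $\widetilde h$ be its inflation to $\g_\tau$, extended by zero.

Harish-Chandra induction $R_{\mathsf L}$ and restriction ${}^*R_{\mathsf L}$ of invariant functions on $\mathsf g_\tau(\mathbf F_q)$ satisfy the Mackey formula. Its proof uses only the Bruhat decomposition, and is valid in all characteristics (compare \cite[Chapter 3]{Le}). We use its usual consequences. The space of invariant functions is the direct sum, over classes of Levi factors $\mathsf M$ of rational parabolic subgroups, of the spaces induced from cuspidal functions on $\mathsf m$. If $W_\tau$ is the relative Weyl group of $\mathsf G_\tau$, then $R_{\mathsf L}{}^*R_{\mathsf L}$ acts on the summand of $\mathsf M$ by $|(W_\tau/W^{\mathsf L})^{W^{\mathsf M}}|$. If $c_{\mathsf M}$ is the cuspidal part of the constant function $1$ on $\mathsf m(\mathbf F_q)$, then
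\begin{equation}\label{HCseries}
1=\sum_{\mathsf M}|N_{W_\tau}(\mathsf M)/W^{\mathsf M}|^{-1}R_{\mathsf M}(c_{\mathsf M}).
\end{equation}
We write $c_\tau$ for $c_{\mathsf G_\tau}$.

\begin{lemm}\label{hx}
For each vertex $x$, there is a cuspidal invariant function $h_x:\mathsf g_x(\mathbf F_q)\to R$ which agrees with $c_x$ on nilpotent elements, and whose Fourier transform vanishes on nilpotent elements.
\end{lemm}

\begin{proof}
The absolute Weyl group of $\mathsf G_x$ is a subgroup of the relative Weyl group of $G_{sc}$ over the maximal unramified extension, acting on the same nonzero vector space. By \S\ref{Yset}, Lemma \ref{springer} applies. Let $h_x$ be the cuspidal part of the function it provides.

The group $W_x$ is a reflection subgroup of full rank in $W$. Write $\mathcal Y=\coprod_i W_x/W^{\mathsf L_i}$ and put $A=\sum_iR_{\mathsf L_i}{}^*R_{\mathsf L_i}$. By $(*)$, $A$ acts by $\ell^d$ on the summand of a Levi subgroup of corank $d$. The cuspidal projector is therefore
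\[
\prod_{d=1}^{\operatorname{rank}W}\frac{A-\ell^d}{1-\ell^d},
\]
and it preserves $R$-valued functions.

Each $R_{\mathsf L}{}^*R_{\mathsf L}$ is a sum of operators of the following kind: restrict to a parabolic subalgebra $\mathsf p=\mathsf l\oplus\mathsf u$, average over cosets of $\mathsf u$, and extend by zero. On Fourier transforms, this restricts to $\mathsf u^\perp$ and averages over cosets of $\mathsf p^\perp$. In both cases, nilpotence depends only on the Levi component. So the projector preserves vanishing on nilpotent elements, both for functions and for their Fourier transforms. The lemma follows.
\end{proof}

The next identity is a variant of the Euler--Poincaré argument of \cite{Ko1}.

\begin{lemm}\label{gram}
Let $X\in\g_{sc}$ be regular and elliptic, and suppose that it lies in some $\g_x$. Then $\sum_x\widetilde c_x(X)=1$, the sum being over the vertices of $\mathcal B$.
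\end{lemm}

\begin{proof}
The facets $\sigma$ with $X\in\g_\sigma$ form a nonempty convex subcomplex. It is finite because $X$ is elliptic. Hence
\[
\sum_\sigma(-1)^{\dim\sigma}1_{\g_\sigma}(X)=1.
\]
For a face $\sigma$ of $\tau$, let $\beta(\sigma,\tau)$ be the normalized interior angle of $\tau$ at $\sigma$, with $\beta(\tau,\tau)=1$. The facets $\tau\geqslant\sigma$ correspond to the rational parabolic subgroups of $\mathsf G_\sigma$. Those with a given Levi factor $\mathsf M$ have angles summing to $1$. They are permuted freely by $N_{W_\sigma}(\mathsf M)/W^{\mathsf M}$, and two of them are conjugate exactly when they lie in the same orbit. So \eqref{HCseries} reads
\[
1_{\g_\sigma}=\sum_{\tau\geqslant\sigma}\beta(\sigma,\tau)\,\widetilde c_\tau .
\]
Substitute this in the first identity. By Gram's relation \cite[\S14.1]{Gr}, the sum $\sum_{\sigma\leqslant\tau}(-1)^{\dim\sigma}\beta(\sigma,\tau)$ is zero unless $\tau$ is a vertex.
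\end{proof}

\begin{prop}\label{delta}
If $f\in I(\g)$ is cuspidal and almost integral, then $f(0)\in R$.
\end{prop}

\begin{proof}
Restrict $f$ to $\g_{sc}$; it remains cuspidal and almost integral for the action of $G(F)$. Choose the functions $h_x$ of Lemma \ref{hx} equivariantly under $G_{sc}(F)$, and put
\[
D(\phi)=\sum_x\int\phi(X)\widetilde h_x(X)\,dX,\qquad\phi\in\Sc(\g_{sc}).
\]

This sum is finite. Indeed, by cuspidality, $\widetilde h_x$ has integral zero on $Y+\mathfrak n$ for every proper parabolic subalgebra $\mathfrak m\oplus\mathfrak n$ and every $Y\in\mathfrak m$. Let $a$ be an element of a maximal split torus of $M$ which strongly expands $\mathfrak n$. Then ${}^a\phi$ is invariant under a large lattice of $\mathfrak n$, and its support has small component in the opposite nilradical. So ${}^a\phi$ is orthogonal to $\widetilde h_x$. By the Cartan decomposition, the function $g\mapsto\int{}^g\phi\cdot\widetilde h_x$ has compact support.

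Thus $D$ is an integral distribution. The image of $G_{sc}(F)$ in $G_{ad}(F)$ has finite index, prime to $\ell$ by (H). We replace $D$ by its average over the quotient.

By \cite[Proposition 4.3]{MP}, nilpotent elements of a parahoric lattice, or of its analogue in the dual, have nilpotent reduction. By compactness, so do all of their elements lying over a sufficiently small neighbourhood $\omega$ of $0$. Lemmas \ref{hx} and \ref{gram} then give two facts.
\begin{enumerate}
\item $\widehat D$ vanishes over $\omega$, and is supported in the closure of the set of conjugates of a compact set. In particular, $D$ is a locally integrable function \cite[Theorem 4.4]{HC}.
\item $D(X)=1$ for all regular elliptic $X$ close to $0$.
\end{enumerate}

Dilations preserve the hypotheses on $f$ and the value $f(0)$. We may therefore suppose that $\widehat f$ is supported close to $0$. Since $\widehat f$ is cuspidal, (2) and Weyl's integration formula give
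\[
f(0)=\int\widehat f=D(\widehat f)=\widehat D(f).
\]
By (1), the last term equals $\widehat D(f-1_\omega f)$. It lies in $R$ because $f-1_\omega f$ is integral.
\end{proof}

\section{Proof of Theorems \ref{lie} and \ref{density}}

\subsection{}
We first pass from ordinary to stable orbital integrals.

\begin{lemm}\label{stable}
Let $G$ be quasi-split and satisfy \textup{(H)}. Suppose that $G$ has \textup{(P)}, and that $G_s$ has \textup{(D)} for every noncentral semisimple $s$. Then $G$ has \textup{(SP)}.
\end{lemm}

\begin{proof}
Let $f\in SI(\g)$ be almost integral. By Proposition \ref{cusp}, we may suppose that it is cuspidal. Let $f^\circ\in I(\g)$ be the lift given by (A). By Lemma \ref{Dalmost} and (P), it suffices to prove that $J(s,f^\circ)\in R$ for every noncentral semisimple $s$.

If $s$ is not elliptic, the descent of $f^\circ$ at $s$ is zero, and so is $J(s,f^\circ)$.

Suppose that $s$ is elliptic, and let $s'$ be stably conjugate to $s$. An elliptic maximal torus $T$ of $G_s$ transfers to $G_{s'}$. For small regular $X\in\mathfrak t$, with image $X'$, we have
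\[
J(s+t^2X,f^\circ)=J(s'+t^2X',f^\circ),\qquad 0<|t|\leqslant1.
\]
Remove the Weyl discriminants, and compare the terms of degree zero in $|t|$ of the two germ expansions. By (K), we get $e(G_s)J(s,f^\circ)=e(G_{s'})J(s',f^\circ)$.

The integral stable distribution of (K) therefore takes the value $\pm n_sJ(s,f^\circ)$ on $f$, where $n_s$ is the number of classes in the stable class of $s$. This value lies in $R$, since $f$ is integral at $\chi(s)$. Now $n_s$ is the order of a subgroup of $H^1(F,G_s)$. As $G_s$ is a product of linear, unitary, symplectic and special orthogonal groups, $n_s$ is a power of $2$, hence a unit.
\end{proof}

\begin{coro}\label{SPA}
If $n\geqslant2$ and $\ell\nmid 2n$, a quasi-split absolutely almost simple group of type $A_{n-1}$ has \textup{(SP)}.
\end{coro}

\begin{proof}
The group $\GL_n$ and the quasi-split unitary groups have (P), by Propositions \ref{cusp}, \ref{delta} and \ref{strata}. They have (SP), by Lemma \ref{stable} and Corollary \ref{typeA}. To pass to the derived algebra, tensor with the characteristic function of a lattice of the centre.
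\end{proof}

Here and below we use that $SI(\g)$ and its integral elements depend only on the Lie algebra $\g$.

\subsection{}
We now treat the distributions \eqref{mua}.

\begin{lemm}\label{minimal}
Let $\ell$ be odd and $G=\Sp_{2n}$. For $\eta\in F^\times/F^{\times2}$, let $H_\eta$ be the quasi-split endoscopic group $\SO_{2n}$ of discriminant $\eta$, and put $T_\eta(f)=f^{H_\eta}(0)$. Then each $\mu_a$ is an $R$-linear combination of the $T_\eta$.
\end{lemm}

\begin{proof}
The distribution $T_\eta$ is well defined by (K), and it is supported on $\N$. Replacing $f$ by $f(t^2\,\cdot)$ multiplies $T_\eta(f)$ by $|t|^{\dim H_\eta-\dim G}=|t|^{-2n}$. It multiplies the integral over a nilpotent orbit $O$ by $|t|^{-\dim O}$. So $T_\eta$ is a complex combination of integrals over orbits of dimension $2n$, that is, of the $\mu_a$.

For regular $X$, the quadratic form $v\mapsto\langle X,X_v\rangle$ has discriminant $\delta(X)=(-1)^n\det X$. Weil's formula for Gaussian integrals gives
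\[
\widehat\mu_a(X)=(a,\delta(X))\,u(X),
\]
where $(\ ,\ )$ is the Hilbert symbol and $u(X)$ is a unit independent of $a$. Put
\[
\lambda_\eta=|F^\times/F^{\times2}|^{-1}\sum_a(a,\eta)\mu_a .
\]
Since $\ell$ is odd, the $\lambda_\eta$ and the $\mu_a$ have the same $R$-span. The value $\widehat\lambda_\eta(X)$ is a unit if $\delta(X)=\eta$, and is zero otherwise.

By (W), $\widehat T_\eta(f)$ is a root of unity times $\int f^{H_\eta}$. By Weyl's integration formula, $\widehat T_\eta(X)$ is therefore a unit times $\sum_Y\Delta(Y,X)$, where $Y$ runs over the stable classes corresponding to $X$. There are none unless $\delta(X)=\eta$. It follows that $T_\eta=b\lambda_\eta$ for some $b\in\mathbf C$.

If $\delta(X)=\eta$, there are two classes $Y$, distinguished by the sign of the Pfaffian. Take such an $X$ in a Kostant section. The two transfer factors are then equal, by \cite[Theorem 5.1]{Ko2}. So $b$ is twice a unit, hence a unit.
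\end{proof}

\subsection{}
Let $\mathrm T(r)$ be the assertion that Theorem \ref{lie} holds, over all finite extensions of $\mathbf Q_p$, for groups whose absolutely simple factors have rank at most $r$. The assertion $\mathrm T(0)$ is clear.

\begin{prop}\label{BCD}
Suppose that $\ell$ is odd and that $\mathrm T(r-1)$ holds. Then the nonabelian groups $\Sp(V)$ and $\SO(V)$ of absolute rank at most $r$ have \textup{(P)} and \textup{(D)}. The quasi-split ones have \textup{(SP)}.
\end{prop}

\begin{proof}
We use induction on $\dim V$, treating orthogonal groups first in each dimension. The centralizer of a nonzero semisimple element is a product of linear and unitary groups and of a smaller group of the same kind. It has (D), by induction, Corollary \ref{typeA} and Lemma \ref{centre}(3). By Lemmas \ref{Dalmost} and \ref{stable}, it is thus enough to prove (P).

Let $f$ be almost integral. By Proposition \ref{cusp}, we may suppose that it is cuspidal. Then $f(0)\in R$, by Proposition \ref{delta}.

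Suppose that $G=\SO(V)$. Write $f=f^++f^-$ under the action of $\mathrm O(V)$. Both parts are cuspidal and almost integral, and $f^+$ is integral by Proposition \ref{strata}. The integral of $f^-$ over an $\mathrm O(V)$-stable nilpotent orbit is zero. Any other nilpotent orbit has only even Jordan blocks. It is then the only rational orbit in its geometric orbit, and it is the Richardson orbit of its Jacobson--Morozov parabolic subgroup $MN$. Its orbital integral is a multiple of $\phi\mapsto\phi_M(0)$, and so vanishes on cuspidal elements. Thus all nilpotent orbital integrals of $f^-$ vanish, and $f^-$ is zero near $0$.

Suppose that $G=\Sp_{2n}$. By Lemma \ref{away} and $\mathrm T(r-1)$, the element $f^{H_\eta}$ is integral at all nonzero points. So it is integral, by (SP) for $\SO_{2n}$, or by Lemma \ref{centre}(1) if $n=1$. Hence $T_\eta(f)\in R$ for all $\eta$. Lemma \ref{minimal} gives $\mu_a(f)\in R$, and Proposition \ref{strata} applies.
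\end{proof}

\subsection{}
We now deduce $\mathrm T(r)$ from $\mathrm T(r-1)$. With Proposition \ref{BCD} and Corollary \ref{typeA}, this will prove Theorems \ref{lie} and \ref{density}.

On Lie algebras, each side of \eqref{match} is an integral over a whole stable orbit. The problem is therefore unchanged if we replace $G$ by the product of $G_{sc}$ and its connected centre. It is also compatible with products and with restriction of scalars. We may thus suppose that $G$ is absolutely almost simple, of rank $r$.

Let $f$ be integral. A good prime for $G$ is good for each $G_s$. By Lemma \ref{away}, $f^H$ is integral at every nonzero point. If $\h$ has nonzero centre, Lemma \ref{centre}(1) concludes the proof. If $H$ is the quasi-split inner form $G^*$ and $G$ is quasi-split, transfer is a unit times the identity. Over a $p$-adic field, groups of types $G_2$, $F_4$, $E_8$, ${}^2E_6$, ${}^3D_4$ and ${}^6D_4$ are always quasi-split \cite{Ti}. Two cases remain.

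\smallskip
\emph{Case 1: $H=G^*$, and $G$ is of type $A$, $E_6$ or $E_7$ and is not quasi-split.}

Then $\g$ has no distinguished nilpotent element. Indeed, the weighted Dynkin diagram of a rational nilpotent element has label $0$ on the nodes of the anisotropic kernel. In type $A$, the only distinguished orbit is the regular one, and it has no label $0$. In Bourbaki's numbering, the anisotropic kernel contains node $1$ in type $E_6$ and node $7$ in type $E_7$ \cite{Ti}. All distinguished diagrams have label $2$ at that node \cite[\S8.4]{CM}.

Let $S$ be an integral stable distribution on $\h$. For $\phi\in\Sc(\g,R)$, let $D(\phi)$ be the class of $S(\phi^H)$ in $\mathbf C/R$. If $\phi$ vanishes on $\N$, then $\phi^H$ is zero near $0$, and so is integral. Thus $D$ is supported on $\N$. By (W), $\widehat D$ is obtained in the same way from a unit multiple of $\widehat S$, which is again integral and stable. So $\widehat D$ is supported on $\N$ too. Proposition \ref{uncertainty} gives $D=0$. By Lemma \ref{free}, $f^H$ is integral.

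\smallskip
\emph{Case 2: $H$ is semisimple, and either $H\ne G^*$, or $G$ is of type $B$, $C$ or $D$ without triality.}

In type $A$, the only semisimple endoscopic group is $G^*$. So $G$ is not of type $A$, and $\ell$ is odd. The Dynkin diagram of $\widehat H$ is obtained by deleting a node from the extended diagram of $\widehat G$.

If $G$ has type $B$, $C$ or $D$, the simple factors of $\h$ are symplectic or orthogonal Lie algebras over extensions of $F$. No triality occurs. Indeed, outside type $D_4$, the Galois group acts on the roots by signed permutations. In type $D_4$, a proper semisimple $H$ has type $4A_1$.

For exceptional $G$, the possible types of $\widehat H$ are as follows.
\[
\begin{array}{c|l}
G_2&A_2,\ 2A_1\\
F_4&B_4,\ A_1+C_3,\ 2A_2,\ A_1+A_3\\
E_6&A_1+A_5,\ 3A_2\\
E_7&A_1+D_6,\ A_7,\ A_2+A_5,\ A_1+2A_3\\
E_8&D_8,\ A_8,\ A_1+A_7,\ A_1+A_2+A_5,\ 2A_4,\ A_3+D_5,\ A_2+E_6,\ A_1+E_7
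\end{array}
\]
Each entry other than $B_4$ and $D_8$ has a component $A_{n-1}$ in which $n$ is a product of bad primes for $G$.

In every case, therefore, some $F$-simple factor of $\h$ has (SP), by Proposition \ref{BCD} or Corollary \ref{SPA}. Lemma \ref{centre}(2) shows that $f^H$ is integral. This proves $\mathrm T(r)$. \qed

\section{Proof of Theorems \ref{main} and \ref{JL}}

\subsection{}\label{zred}
Choose a central extension $\widetilde G\to G$ by an induced torus $Z$, with $\widetilde G_{der}$ simply connected. The corresponding extension $\widetilde H$ of $H$ is endoscopic for $\widetilde G$, and its transfer factor is obtained from $\Delta$ \cite[\S4.4]{LS1}.

Integration over $Z(F)$ maps the $R$-valued test functions on $\widetilde G(F)$ onto those on $G(F)$, and likewise for $H$. It carries matching functions to matching functions. To prove Theorem \ref{main}, we may therefore suppose that $G_{der}$ is simply connected. Centralizers of semisimple elements of $G$ are then connected.

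\begin{rema}\label{zext}
If the endoscopic datum has no $L$-embedding, one defines $f^H$ as a function on $\widetilde H(F)$ transforming by a character of $Z(F)$. This character takes unit values when the transfer factor does. Integrating against it shows that Theorem \ref{main} holds in this setting as well.
\end{rema}

\subsection{}
Let $f$ be $R$-valued, and let $\Psi(\gamma_H)$ be the right-hand side of \eqref{match}. Cutting by stably invariant open and closed sets, as in \cite[\S2.2]{LS2}, reduces us to a local statement. For each semisimple $\epsilon\in H(F)$, we must find an $R$-valued function whose stable orbital integrals equal $\Psi$ near the stable class of $\epsilon$.

We may choose $\epsilon$ in its stable class so that the connected centralizer $H_\epsilon$ is quasi-split. The nearby strongly regular stable classes are then those of $\epsilon\exp Y$, with $Y\in\h_\epsilon$ small.

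By descent and (LS), the function $Y\mapsto\Psi(\epsilon\exp Y)$ is a finite sum of units times stable orbital integrals of transfers. These are transfers of $R$-valued functions on the Lie algebras of semisimple centralizers in $G$. The prime $\ell$ is good for these centralizers. Theorem \ref{lie} therefore gives $h\in\Sc(\h_\epsilon,R)$ such that
\[
SJ(Y,h)=\Psi(\epsilon\exp Y)
\]
for small $Y$ in general position.

Cut $h$ off near the nilpotent cone and push it forward to $H(F)$, as in \S\ref{descent}. The result is $R$-valued. Its stable orbital integral at $\epsilon\exp Y$ is
\[
\sum_{\xi\in\Xi}SJ(\xi Y,h)=|\Xi|\,\Psi(\epsilon\exp Y),
\]
where $\Xi=(Z_H(\epsilon)/H_\epsilon)(F)$ acts on the stable classes of $\h_\epsilon$.

By \cite{St2}, $|\Xi|$ divides the order of $\pi_1(H_{der})$. Since $G_{der}$ is simply connected, $\pi_1(H_{der})$ is the torsion subgroup of the quotient of the coroot lattice of $G$ by that of $H$. The coroots of $H$ form a closed subsystem, so the order of this torsion subgroup is a product of bad primes. Hence $|\Xi|$ is a unit, and we may divide by it. This proves Theorem \ref{main}. \qed

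\subsection{}
One implication in Theorem \ref{JL} is a special case of Theorem \ref{main}. For the other, suppose that $f^H$ is $R$-valued.

Every semisimple $\gamma\in\GL_m(D)$ corresponds to a semisimple $\gamma_H\in\GL_n(F)$. With compatible measures, $J(\gamma,f)=\pm J(\gamma_H,f^H)$, by \cite[\S3, Proposition 2]{Ko1}. So all semisimple orbital integrals of $f$ lie in $R$.

The centralizer of $\gamma$ is a product of linear groups over division algebras. It has (D), by Corollary \ref{typeA} and Lemma \ref{centre}(3). By descent and the exponential map, $f$ is equivalent to an $R$-valued function near the class of $\gamma$. A finite partition by invariant open and closed sets completes the proof. \qed

\section{Proof of Theorem \ref{sharp}}

Let $T$ be a split maximal torus of $G$. Since $\ell$ is bad, it occurs as a coefficient of the highest root of $\widehat G$. Deleting the corresponding node from the extended diagram gives a split elliptic endoscopic group $H$. It has maximal torus $T$, and its fundamental group has order $\ell$.

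The barycentre of an alcove defines an element of finite order in the simply connected cover of $H$. This element is regular, and its class is stable under multiplication by the centre. Its image $\epsilon\in T$ therefore has connected centralizer $T$ in $H$, and its stabilizer $\Xi$ in the Weyl group of $H$ has order $\ell$. If $F$ contains sufficiently many roots of unity, then $\epsilon\in T(F)$.

Since $H^1(F,T)$ is trivial, the stable class of a strongly regular $t\in T(F)$ is a single conjugacy class, in $G$ and in $H$.

Let $h$ be an $R$-valued test function on $H(F)$. By descent, there is an $R$-valued locally constant function $h_\epsilon$ on $T(F)$ such that
\begin{equation}\label{divisible}
SJ(t,h)=\sum_{\xi\in\Xi}h_\epsilon(\xi t)=\ell\,h_\epsilon(\epsilon)\in\ell R
\end{equation}
for all strongly regular $t$ sufficiently close to $\epsilon$.

On the other hand, $G$ is simply connected. Its adjoint quotient $\chi$ has a section over $F$, and is a submersion along this section \cite{St1}. So there is an $R$-valued test function $f$ whose integral along the fibres of $\chi$ equals $1$ near $\chi(\epsilon)$. For strongly regular $t$ near $\epsilon$, the fibre through $t$ is its conjugacy class. Hence $J(t,f)$ is a unit.

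Any transfer of $f$ then satisfies $SJ(t,f^H)=\Delta(t,t)J(t,f)\in R^\times$ for these $t$. By \eqref{divisible}, it cannot be $R$-valued. \qed

\end{document}
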